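\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tE}{\tilde{\mathbb{E}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ram}{\mathsf{Ram}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sum of Squares Proofs of Ramsey's Theorem\\ Save Exactly One Exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
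\maketitle

\begin{abstract}
We determine the Sum of Squares degree of Ramsey's theorem. For fixed $r\ge 3$ and $q\ge 4$, the least degree needed to prove that every $q$-coloring of the $r$-subsets of some large set has a monochromatic $k$-set is a tower of height $r-1$ in $\Theta(k)$, one exponential below the Ramsey number. In particular, the theorem for triples requires degree $2^{\Omega(k)}$ however large the ground set is. For graphs there are polynomial-size proofs of degree $O(k^2)$, so the known exponential lower bounds for weaker systems do not extend to Sum of Squares. Our construction also shows that no constant degree solves approximate graph homomorphism.
\end{abstract}

\section{Introduction}

\emph{Ramsey's theorem} states that for all $r,k,q$ there is an $n$ such that every $q$-coloring of the $r$-subsets of $[n]$ has a monochromatic $k$-set. The least such $n$ is the Ramsey number $R_r(k;q)$. Krishnamurthy and Moll~\cite{KM81} proposed this statement as a source of hard tautologies, and it has been a test case in proof complexity ever since. For graphs, and with $n=4^k$, Pudl\'ak~\cite{Pud12} proved an exponential lower bound on the size of resolution proofs. Lauria~\cite{Lau16} proved that cutting planes proofs need rank exponential in $k$, leaving open the corresponding question for the semidefinite hierarchies.

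The question is particularly natural for the \emph{Sum of Squares} (SOS), or \emph{Lasserre}, hierarchy. Its symmetric version is the semidefinite method in Razborov's flag algebras~\cite{Raz07}, which has produced a number of the best known upper bounds on small Ramsey numbers~\cite{LP21}. Such computations look at only a few vertices at a time, and yet they prove statements about many more. It was not known how far this saving can go.

In this work we show that the saving is exactly one exponential. Up to a polynomial, and a linear change in $k$, the SOS degree of Ramsey's theorem for $r$-sets is the Ramsey number for $(r-1)$-sets. The only case in which our bounds do not match in this sense is that of triples with two or three colors.

\subsection{Our results}

It is convenient to measure a polynomial by the number of vertices that its monomials touch. A real function on the $q$-colorings of $\binom{[n]}{r}$ is \emph{$S$-local} if it depends only on the colors of the $r$-subsets of $S$. Let $\cP_d$ be the span of the $S$-local functions with $|S|\le d$.

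\begin{definition}[Pseudo-expectation]\label{def:pe}
A \emph{level-$d$ pseudo-expectation} for the formula $\Ram_r(n,k,q)$ is a linear map $\tE:\cP_{2d}\to\R$ with the following properties.
\begin{description}
\item[Normalization] $\tE[1]=1$.
\item[Positivity] $\tE[p^2]\ge0$ for all $p\in\cP_d$.
\item[Axioms] $\tE[f]=0$ if $f$ is $S$-local, $|S|\le 2d$, and $f$ vanishes unless $S$ contains a monochromatic $k$-set.
\end{description}
Let $L_r(k;q)$ be the least $d$ such that, for some $n$, no level-$d$ pseudo-expectation exists.
\end{definition}

In the usual variables, which indicate the color of each $r$-set, a monomial of degree $D$ touches at most $rD$ vertices, and an $S$-local function has degree at most $\binom{|S|}{r}$. Thus a level-$d$ pseudo-expectation rules out SOS refutations of degree $2d/r$, and for fixed $r$ the level and the degree are polynomially related. Our main result is the following.

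\begin{theorem}[Main Result]\label{thm:main}
Let $r,q\ge2$.
\begin{enumerate}
\item Let $k>r$ and $s=R_{r-1}(k-1;q)$. If $n>\sum_{i=0}^{s-1}q^{\binom{i}{r-1}}$, then $\Ram_r(n,k,q)$ has no level-$s$ pseudo-expectation.
\item Let $r\ge 3$, $\ell\ge r-1$ and $400d^6<R_{r-1}(\ell;q)$. Then for every $n$ there is a level-$d$ pseudo-expectation for $\Ram_3(n,\ell+1,2q)$ if $r=3$, and for $\Ram_r(n,2\ell+r-4,q)$ if $r\ge4$.
\end{enumerate}
\end{theorem}

Let $\tw_1(x)=x$ and $\tw_{i+1}(x)=2^{\tw_i(x)}$. It is classical that $R_r(k;q)=\tw_r(\Theta(k))$ for fixed $r\le 2$ and $q\ge2$, and for fixed $r\ge3$ and $q\ge4$~\cite{ER52,EHR65,CFS10}. Also $L_r(k;q)\ge k/2$, since there are no axioms at lower levels. We therefore get:

\begin{corollary}
For fixed $r\ge2$ and $q\ge4$ we have $L_r(k;q)=\tw_{r-1}(\Theta(k))$. For two colors, $L_2(k;2)\le 2k-3$, and for fixed $r\ge4$ and large $k$,
\[
\Omega\Big(R_{r-1}\big(\lfloor (k-r)/2\rfloor+2;2\big)^{1/6}\Big)\le L_r(k;2)\le R_{r-1}(k-1;2).
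\]
\end{corollary}

For graphs with two colors and $n=4^k$, the proof of Part 1 gives an explicit refutation of degree $O(k^2)$ and size $2^{O(k^2)}$. This is polynomial in the size of the formula, and the degree is within a constant factor of the degree of the axioms. So Lauria's lower bound fails for SOS on graphs, while an exponential lower bound does hold on triples.

\begin{remark}
The pseudo-expectations of Part 2 are invariant under renaming the vertices, and their local distributions do not depend on $n$. Letting $n\to\infty$ in the positivity condition shows that these distributions satisfy every flag algebra inequality that is an averaged square of flags with at most $d$ vertices. Hence no sum of such squares proves that monochromatic sets have positive density.
\end{remark}

The lower bound comes from a general positivity lemma, which has a second application. Brakensiek and Guruswami~\cite{BG21} conjectured that for all non-bipartite loopless graphs $A\to B$, it is NP-hard to distinguish graphs that map homomorphically to $A$ from graphs that do not map to $B$. We prove the analogue for constant-degree SOS.

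\begin{theorem}\label{thm:hom}
For every non-bipartite graph $A$, every loopless graph $B$ and every $D$, there is a graph $X$ with no homomorphism to $B$ such that degree-$D$ SOS cannot refute the existence of a homomorphism from $X$ to $A$.
\end{theorem}

Theorem~\ref{thm:hom} is qualitative. Its proof uses no PCP machinery, but $X$ is enormous compared with $D$, and we do not compete with the quantitative gaps that hardness reductions may give for particular graphs $A$. We also prove no lower bounds on the size of SOS proofs, and we have not optimized the exponent $6$.

\subsection{Related works}

Pudl\'ak~\cite{Pud91} gave quasi-polynomial bounded-depth Frege proofs of Ramsey's theorem for graphs when $n=4^k$. Kraj\'\i\v{c}ek~\cite{Kra11} showed that such proofs must be exponentially long when $n$ is the exact Ramsey number, by a reduction from the pigeonhole principle. The related idea of injecting the vertices into a smaller good coloring shows that the Sherali--Adams hierarchy needs to look at $R_r(k;q)$ vertices. It does not carry over to SOS, which proves the pigeonhole principle. Hatami and Norine~\cite{HN11} showed that some true inequalities between subgraph densities have no sum of squares proof at all. We are not aware of earlier superpolynomial SOS degree lower bounds for Ramsey's theorem.

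The combinatorics in our proofs is classical. The upper bound follows the argument of Erd\H{o}s and Rado~\cite{ER52}. The lower bound uses the stepping-up coloring of Erd\H{o}s and Hajnal (see~\cite{EHR65,GRS90}), and Theorem~\ref{thm:hom} uses the color reduction of Cole and Vishkin~\cite{CV86}. Ciardo and \v{Z}ivn\'y~\cite{CZ23,CZ24} proved lower bounds for approximate coloring and homomorphism against hierarchies that combine linear or semidefinite programming with integer linear equations. Those hierarchies are not known to capture SOS. Their use of cliques and iterated line digraphs is close to our use of shift graphs.

Like the SOS lower bounds for random constraint satisfaction problems~\cite{BCK15,KMOW17}, ours starts from consistent local distributions, and the difficulty is positivity. Barak, Chan and Kothari~\cite{BCK15} prove positivity by splitting a polynomial into orthogonal pieces, each of which involves so few variables that it sees a true distribution. Our proof has the same form, but our pieces involve infinitely many hidden variables and are only approximately local.

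\section{Overview of our proof}

Fix a coloring $\chi$ of the $(r-1)$-subsets of $[N]$ with no large monochromatic set. The stepping-up construction turns $\chi$ into a coloring of the $r$-sets of binary strings of length $N$. It sorts $r$ strings, finds the positions at which consecutive strings first differ, and applies $\chi$ to these positions. We call the positions \emph{levels}. The construction stops at $2^N$ vertices because it runs out of levels.

We give every vertex an infinite random string, and pretend that there is a random injection $\phi$ from the infinite set of levels into $[N]$. Any $N$ vertices branch at fewer than $N$ levels, and on those levels $\phi$ can be a true injection. This gives consistent local distributions with no large monochromatic set, for any number of vertices.

The pretense that $\phi$ is injective is easy to refute if one has direct access to $\phi$. Let $h:[N]\to\R$ have mean $0$ and variance $1$. Then
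\[
\tE\Big[\Big(\sum_t a_t\,h(\phi(t))\Big)^2\Big]=\sum_t a_t^2-\frac1{N-1}\sum_{t\ne t'}a_ta_{t'},
\]
and this is negative if the weights $a_t$ are spread evenly over more than $N$ levels. However, a polynomial in the colors sees $\phi$ only through the strings. Two random strings first differ at level $t$ with probability $2^{-t}$, and for $a_t=2^{-t}$ the expression above equals $\frac13-\frac{2}{3(N-1)}$, which is nonnegative for $N\ge3$.

A polynomial can try to do better in two ways. It can single out some vertices, and so reach the levels at which they branch, however deep these are. It can also take linear combinations in which the contributions of the first levels cancel. We handle the first possibility by an orthogonal decomposition. Each piece singles out at most $2d$ levels, which we call \emph{anchors}, and between anchors its weights are combinations of the sequences $2^{-t},2^{-2t},\dots,2^{-dt}$. The second possibility is then limited by interpolation, since such a combination cannot be small on its first $\mathrm{poly}(d)$ terms and large later. So every piece is concentrated on $\mathrm{poly}(d)$ levels, where its quadratic form is diagonally dominant.

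\paragraph{The upper bound.} The Erd\H{o}s--Rado argument repeatedly picks a vertex from a set of candidates. SOS cannot pick a vertex, but it can sum over all choices, which multiplies the desired inequality by the number of candidates. One square divides this factor out again. The details are in Appendix~\ref{sec:upper}.

\section{Preliminaries}

We write $\N=\{1,2,\dots\}$ and $(N)_j=N(N-1)\cdots(N-j+1)$. Logarithms are to base $2$. We need the Efron--Stein decomposition~\cite{ES81} for a form that is not assumed to be positive.

\begin{fact}\label{fact:es}
Let $Y_1,Y_2,\dots$ be finitely or countably many independent random variables. Let $F$ be a bounded function of them, with values in a separable Banach space that carries a bounded symmetric bilinear form. For finite $J$ put
\[
F_J=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\,\E[F\mid Y_{J'}].
\]
Then $\E\ip FF=\lim_{L\to\infty}\sum_{J\subseteq[L]}\E\ip{F_J}{F_J}$. Moreover, $F_J=0$ if $F$ does not depend on some $Y_j$ with $j\in J$.
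\end{fact}

Indeed, $F_J$ depends only on $Y_J$ and averages to zero over each $Y_j$ with $j\in J$, so distinct components are orthogonal. The components with $J\subseteq[L]$ sum to $\E[F\mid Y_{[L]}]$, which converges to $F$ in $L^2$.

We also need the following interpolation bound.

\begin{lemma}\label{lem:interp}
Let $m\le d$, and let $F(s)=\sum_{c\in[d]^m}2^{-c\cdot s}v_c$, where the $v_c$ lie in a normed space. Suppose that $\|F(s)\|\le\mu$ for all integer vectors $s$ with $(i-1)d<s_i\le id$ for every $i$. Then $\|v_c\|\le2^{4d^4}\mu$ for every $c$.
\end{lemma}

\begin{proof}
Consider one variable, with $\|F(s_0+i)\|\le\mu$ for all $i\in[d]$, where $0\le s_0\le d^2$. The polynomial $\sum_{c=1}^d2^{-cs_0}v_cz^{c-1}$ has norm at most $2^d\mu$ at the $d$ points $z=2^{-i}$. These points are at least $2^{-d}$ apart, so their Lagrange polynomials have coefficients at most $2^{d-1}2^{d(d-1)}\le 2^{d^2}$. Hence $\|v_c\|\le 2^{d^3}d\,2^d2^{d^2}\mu\le2^{4d^3}\mu$. Apply this to the $m$ variables in turn.
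\end{proof}

\section{Branching levels, and the definition of the pseudo-expectation}

For the rest of the proof we fix $n$, $d\ge1$ and $N\ge400d^6$. Let $x_1,\dots,x_n$ be independent uniform strings in $\{0,1\}^{\N}$. They are almost surely distinct.

\subsection{Views}

Let $\delta(i,j)$ be the least $t$ with $x_i(t)\ne x_j(t)$. For $S\subseteq[n]$ let $\Delta(S)=\{\delta(i,j):i\ne j\in S\}$. Each level in $\Delta(S)$ refines the partition of $S$ by prefixes, so $|\Delta(S)|<|S|$ if $S\neq\emptyset$.

\begin{definition}[Views and rules]
Let $\Delta(S)=\{t_1<\dots<t_m\}$. The \emph{matrix} of $S$ is $M=(x_i(t_a))_{i\in S,\,a\in[m]}$. Given an injection $\phi:\Delta(S)\to[N]$, the \emph{view} of $S$ consists of $M$ and the tuple $(\phi(t_1),\dots,\phi(t_m))$. A \emph{rule} gives each $r$-set a color as a function of its view.
\end{definition}

The first column in which rows $i$ and $j$ of $M$ differ is the one that corresponds to $\delta(i,j)$. So the view of $S$ determines the views of all subsets of $S$, and also the lexicographic order of the strings.

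\subsection{Definition of $\tE$}

Fix a rule. For $|S|\le2d$, let $\nu_S$ be the following distribution on colorings of $\binom Sr$: sample the strings, sample a uniform injection $\phi:\Delta(S)\to[N]$, and apply the rule. For an $S$-local function $f$ we set $\tE[f]=\E_{\nu_S}[f]$.

The restriction of a uniform injection is uniform, so the marginal of $\nu_S$ on $S'\subseteq S$ is $\nu_{S'}$. Products of indicators of the first $q-1$ colors on distinct $r$-sets form a basis of all functions, and an $S$-local function is a combination of the $S$-local basis elements. Hence $\tE$ extends to a well-defined linear map on $\cP_{2d}$, with $\tE[1]=1$.

\subsection{The stepping-up rule}

The next lemma is the stepping-up lemma of Erd\H{o}s and Hajnal. We include its proof in the form that we need.

\begin{lemma}\label{lem:step}
Let $r\ge3$, $\ell\ge r-1$ and $N<R_{r-1}(\ell;q)$. There is a rule under which no view contains a monochromatic $k$-set. Here $k=\ell+1$ and the rule uses $2q$ colors if $r=3$, while $k=2\ell+r-4$ and the rule uses $q$ colors if $r\ge4$.
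\end{lemma}

\begin{proof}
Let $\chi$ be a $q$-coloring of $\binom{[N]}{r-1}$ with no monochromatic $\ell$-set. For strings $z_1<z_2<\cdots$ in lexicographic order, let $\delta_i$ be the first level at which $z_i$ and $z_{i+1}$ differ. Then $\delta_i\ne\delta_{i+1}$, and for $i<j$ the strings $z_i$ and $z_j$ first differ at level $\min(\delta_i,\dots,\delta_{j-1})$.

Suppose that $\delta_a,\dots,\delta_b$ is monotone. Then any $r-1$ of its terms, with indices $i_1<\dots<i_{r-1}$, form the $\delta$-sequence of some $r$ of the strings. In the increasing case take $z_{i_1},\dots,z_{i_{r-1}},z_{b+1}$, and in the decreasing case take $z_a,z_{i_1+1},\dots,z_{i_{r-1}+1}$.

If $r=3$, color a triple by $\chi(\{\phi(\delta_1),\phi(\delta_2)\})$ together with the truth value of $\delta_1<\delta_2$. A monochromatic set of $\ell+1$ strings has a monotone $\delta$-sequence. The image of this sequence under $\phi$ is then a monochromatic $\ell$-set for $\chi$, a contradiction.

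If $r\ge4$, color an $r$-set with a monotone $\delta$-sequence by $\chi(\{\phi(\delta_1),\dots,\phi(\delta_{r-1})\})$. Give any other $r$-set color $2$ if $\delta_1>\delta_2<\delta_3$, and color $1$ otherwise. Consider a monochromatic set of $2\ell+r-4$ strings. Its blocks of $r$ consecutive strings show that $\delta_2,\dots,\delta_{2\ell-2}$ do not include both a local maximum and a local minimum. So $\delta_1,\dots,\delta_{2\ell-1}$ changes direction at most once, and has a monotone run of length $\ell$. This gives the same contradiction.
\end{proof}

\section{Injections on infinitely many levels}

In this section we study the quadratic form that comes from pretending that $\phi:\N\to[N]$ is a uniform injection. The form is indefinite. The main result of the section, Lemma~\ref{lem:geom}, says that it is nonnegative on vectors with geometric weights.

\subsection{Harmonic functions}

Let $\cH_m$ be the space of functions $h:[N]^m\to\R$ that vanish on tuples with a repeated entry and sum to zero along each coordinate. In particular $\cH_0=\R$. Let $\|h\|^2$ be the average of $h^2$ over injective tuples. For $T=\{t_1<\dots<t_m\}$ we write $h^T(\phi)=h(\phi(t_1),\dots,\phi(t_m))$. Expectations of such functions are taken over a uniform injection on the levels involved.

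\begin{lemma}\label{lem:harm}
Let $m,m'\le d$.
\begin{enumerate}
\item Every function on the injective tuples $u\in[N]^m$ can be written as $\sum_{U\subseteq[m]}h_U(u_U)$ with $h_U\in\cH_{|U|}$.
\item Let $h\in\cH_m$, $g\in\cH_{m'}$, $|T|=m$, $|T'|=m'$ and $j=|T\setminus T'|$. If $m\ne m'$ then $\E[h^Tg^{T'}]=0$. If $m=m'$ then $|\E[h^Tg^{T'}]|\le j!\,(2/N)^j\,\|h\|\|g\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), subtract the orthogonal projection onto the span of the functions that ignore a coordinate. The remainder, extended by zero, lies in $\cH_m$. Now use induction on $m$.

For (2), the sum of $h^Tg^{T'}$ over injections equals
\[
\sum_{\phi:T\cup T'\to[N]}h^T(\phi)\,g^{T'}(\phi)\prod_{t\in T\setminus T',\ t'\in T'\setminus T}\big(1-\one[\phi(t)=\phi(t')]\big).
\]
Expand the product as a sum over sets of pairs $(t,t')$. If two pairs share an endpoint, then $h$ or $g$ has a repeated argument and the term is zero. If some element of $T\triangle T'$ is in no pair, then summing over its value gives zero. Only perfect matchings between $T\setminus T'$ and $T'\setminus T$ remain. There are none if $m\ne m'$. Otherwise there are $j!$, and by Cauchy--Schwarz each contributes at most $(N)_m\|h\|\|g\|$ in absolute value. The number of injections is $(N)_{m+j}\ge(N)_m(N/2)^j$.
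\end{proof}

Let $\cV$ be the Banach space of families $f=(f_T)$, indexed by the sets $T\subset\N$ with $|T|\le d$, such that $f_T\in\cH_{|T|}$ and $\sum_T\|f_T\|<\infty$. Define
\[
\ip fg=\sum_{T,T'}\E\big[(f_T)^T(g_{T'})^{T'}\big].
\]
Each term is at most $\|f_T\|\|g_{T'}\|$ in absolute value, so this form is bounded. We write $[h]_T$ for the family that equals $h$ at $T$ and is zero elsewhere.

\subsection{Geometric vectors}

Let $A$ be a finite set of nonnegative integers with $0\in A$. We call its elements \emph{anchors}. The \emph{gap} after an anchor $a$ is the set of integers strictly between $a$ and the next anchor, or all integers above $a$ if $a$ is the last anchor.

\begin{definition}[Patterns and geometric weights]
Two subsets of $\N$ of size at most $d$ are equivalent if they contain the same anchors and the same number of elements from each gap. A \emph{pattern} is an equivalence class. Let $P$ be a pattern, and for $T\in P$ let $u_1<\dots<u_m$ be the elements of $T\setminus A$, which we call \emph{free}. A \emph{geometric weight} on $P$ is a function
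\[
w(T)=2^{-c_1u_1-\dots-c_mu_m},
\]
where the $c_i$ are positive integers with sum at most $d$. Let $\cW(A)\subseteq\cV$ be the span of the vectors $\sum_{T\in P}w(T)[h]_T$, over all patterns $P$, geometric weights $w$ on $P$, and $h\in\cH_{|T|}$.
\end{definition}

For $T=\{t_1<\dots<t_m\}$ and $U\subseteq[m]$, write $T_U=\{t_a:a\in U\}$.

\begin{lemma}[Summing out levels]\label{lem:sumout}
If $w$ is a geometric weight on $P$ and $h\in\cH_{|U|}$, then $\sum_{T\in P}w(T)[h]_{T_U}\in\cW(A)$.
\end{lemma}

\begin{proof}
Deleting the $a$-th element of each set maps $P$ into a single pattern $P'$. It suffices to show that summing $w$ over the fibers of this map gives a linear combination of geometric weights on $P'$, since we can then delete the positions outside $U$ one at a time.

If the $a$-th element is an anchor, the map is a bijection and the weight is unchanged. Otherwise the element is a free level $u$ with some exponent $c\ge1$. It ranges strictly between its two neighbors $b<b'$, each of which is a remaining free level, an anchor, or (for $b'$) infinity. We have
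\[
\sum_{b<u<b'}2^{-cu}=\frac{2^{-cb}-2^c\,2^{-cb'}}{2^c-1},
\]
even when the range is empty. Each of the two terms is a constant, or adds $c$ to the exponent of a remaining free level. The exponents stay positive and their sum does not increase.
\end{proof}

\begin{lemma}[Positivity on geometric vectors]\label{lem:geom}
If $|A|\le2d$ and $f\in\cW(A)$, then $\ip ff\ge0$.
\end{lemma}

\begin{proof}
Put $G=20d^4$. Let $H$ consist of the nonzero anchors and the first $G$ elements of each gap, or the whole gap if it has at most $G$ elements. Then $|H|\le42d^5$. Let $K\le(43d^5)^d$ be the number of subsets of $H$ of size at most $d$, and set
\[
\mu=\max_{T\subseteq H}\|f_T\|,\qquad \tau=\sum_{T\not\subseteq H}\|f_T\|.
\]

\begin{claim}\label{clm:tail}
$\tau\le\mu/(4K)$.
\end{claim}

We first finish the proof of the lemma using the claim. Write $f=f'+f''$, where $f'$ consists of the components with $T\subseteq H$. For a given $T\subseteq H$, at most $d^j\binom{|H|}{j}$ sets $T'\subseteq H$ of the same size have $|T\setminus T'|=j$. We have
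\[
\sum_{j\ge1}d^j\binom{|H|}{j}j!\,(2/N)^j\le\sum_{j\ge1}\big(2d|H|/N\big)^j\le\frac13,
\]
because $2d|H|\le 84d^6\le N/4$. Lemma~\ref{lem:harm} and the inequality $2ab\le a^2+b^2$ now give
\[
\ip{f'}{f'}\ge\frac23\sum_{T\subseteq H}\|f_T\|^2\ge\frac23\mu^2.
\]
Also $|\ip{f'}{f''}|\le K\mu\tau\le\mu^2/4$ and $|\ip{f''}{f''}|\le\tau^2\le\mu^2/16$. Hence $\ip ff\ge(\frac23-\frac12-\frac1{16})\mu^2\ge0$.

It remains to prove Claim~\ref{clm:tail}. Call a gap \emph{long} if it has more than $G$ elements. Put two sets in the same \emph{class} if they agree outside the long gaps and have the same number of elements in each long gap. Every class is contained in a pattern.

Fix a class. A set $T$ in it is specified by the offsets $s_1,\dots,s_m$ of its elements in long gaps, where the elements are listed in increasing order and each offset is measured from the preceding anchor. By the definition of $\cW(A)$ there are vectors $v_c$ such that
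\[
f_T=\sum_{c\in[d]^m}2^{-c\cdot s}v_c
\]
throughout the class. Every $s$ with $(i-1)d<s_i\le id$ for all $i$ specifies a set in the class, and this set lies in $H$ since $d^2\le G$. So there are at most $K$ classes, and Lemma~\ref{lem:interp} gives $\|v_c\|\le2^{4d^4}\mu$.

A set that is not contained in $H$ has some $s_i>G$. The sum of $2^{-s_1-\dots-s_m}$ over all such $s\in\N^m$ is at most $m2^{-G}$. Summing over $c$ and over the classes,
\[
\tau\le K\,d^{d+1}\,2^{4d^4-G}\mu .
\]
Finally, $\log d\le d-1$ gives $\log(4K^2d^{d+1})\le13d^2\le G-4d^4$, which proves the claim.
\end{proof}

\section{$\tE$ is positive semidefinite}

We can now prove the lower bound. It follows from the next lemma, which holds for every rule and every $n$.

\begin{lemma}[Main Lemma]\label{lem:main}
If $N\ge400d^6$, then $\tE[p^2]\ge0$ for every $p\in\cP_d$.
\end{lemma}

We first deduce Part 2 of Theorem~\ref{thm:main}. Take $N=R_{r-1}(\ell;q)-1$ and the rule of Lemma~\ref{lem:step}. No coloring in the support of $\nu_S$ has a monochromatic $k$-set, so $\tE$ satisfies the axioms. It is normalized by construction and positive by Lemma~\ref{lem:main}. Part 1 is proved in Appendix~\ref{sec:upper}, and Theorem~\ref{thm:hom} in Appendix~\ref{sec:shift}.

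We turn to the proof of Lemma~\ref{lem:main}.

\subsection{From polynomials to vectors}

Write $p=\sum_Sp_S$, where $p_S$ is $S$-local and $|S|\le d$. Under the rule, $p_S$ is a function of the view of $S$. So for each possible matrix $M$ of $S$, with $m$ columns, it is a function on injective $m$-tuples. Decompose this function by Lemma~\ref{lem:harm} into pieces $h_{S,M,U}$ with $U\subseteq[m]$. Define the random vectors
\[
\Phi_S=\sum_{U\subseteq[m]}[h_{S,M,U}]_{\Delta(S)_U},\qquad \Phi=\sum_S\Phi_S,
\]
where $M$ is the matrix of $S$. These are bounded $\cV$-valued functions of the strings. Since $\Delta(S)\cup\Delta(S')\subseteq\Delta(S\cup S')$, we have $\tE[p_Sp_{S'}]=\E\ip{\Phi_S}{\Phi_{S'}}$. Therefore
\[
\tE[p^2]=\E\ip\Phi\Phi .
\]

\subsection{Local orthogonal pieces}

We apply Fact~\ref{fact:es} twice, first to the vertices and then to the levels.

Applying it to $x_1,\dots,x_n$ gives $\E\ip\Phi\Phi=\sum_R\E\ip{\Psi_R}{\Psi_R}$, where
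\[
\Psi_R=\sum_{R'\subseteq R}(-1)^{|R\setminus R'|}\,\E[\Phi\mid x_{R'}].
\]
As $\Phi_S$ depends only on $x_S$, we have $\Psi_R=0$ for $|R|>d$. Fix $R$ with $|R|\le d$.

Let $\beta_t=(x_i(t))_{i\in R}$ be the $t$-th column of the strings in $R$. Condition on $\sigma$, which we define to be the set $\Delta(R)$ together with the columns $\beta_t$ for $t\in\Delta(R)$. For every $t$, the partition of $R$ by the first $t-1$ bits is determined by $\sigma$. Given $\sigma$, the columns $\beta_t$ with $t\notin\Delta(R)$ are independent, and $\beta_t$ is uniform among the vectors that are constant on the classes of that partition. In particular, two such columns have the same law if no element of $\Delta(R)$ lies between them.

Apply Fact~\ref{fact:es} to $\Psi_R$ and these columns. For a finite set $Z\subset\N\setminus\Delta(R)$, the corresponding component is
\[
\Psi_{R,Z}=\sum_{Z'\subseteq Z}(-1)^{|Z\setminus Z'|}\,\E[\Psi_R\mid\sigma,\beta_{Z'}].
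\]

\begin{lemma}\label{lem:pieces}
If $|Z|>d$ then $\Psi_{R,Z}=0$. Otherwise $\Psi_{R,Z}\in\cW(A)$ almost surely, where $A=\{0\}\cup\Delta(R)\cup Z$.
\end{lemma}

In the second case $|A|\le2d$, so $\ip{\Psi_{R,Z}}{\Psi_{R,Z}}\ge0$ by Lemma~\ref{lem:geom}. Averaging, and summing over $Z$ and $R$, gives $\tE[p^2]\ge0$. So Lemma~\ref{lem:pieces} completes the proof of Lemma~\ref{lem:main}.

\subsection{The pieces are geometric}

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
By linearity it suffices to treat a single term $\E[\Phi_S\mid x_{R'}]$ of $\Psi_R$. Put $Q=S\cap R'$. For a set $T=\{t_1<\dots<t_m\}$ and a possible matrix $M$ of $S$ with $m$ columns, let $\omega(T,M)$ be the probability, given $x_{R'}$, that $\Delta(S)=T$ and that $S$ has matrix $M$. Then
\begin{equation}\label{eq:expand}
\E[\Phi_S\mid x_{R'}]=\sum_{T,M}\omega(T,M)\sum_U[h_{S,M,U}]_{T_U}.
\end{equation}
The weights are nonnegative and sum to one, and the inner sums are bounded. So we may take further conditional expectations term by term.

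We now compute $\omega(T,M)$. Call $(T,M)$ \emph{compatible} if, for all distinct $i,j\in Q$, the first column $a$ in which rows $i$ and $j$ of $M$ differ satisfies $t_a=\delta(i,j)$. This condition is determined by $\sigma$, and $\omega(T,M)=0$ if it fails.

Suppose that it holds. Let $\pi_a$ be the partition of $S$ by the first $a$ columns of $M$, and let
\[
e_a=|S\setminus Q|-\#\{\text{classes of $\pi_a$ disjoint from $Q$}\}.
\]
Then $d\ge e_0\ge e_1\ge\dots\ge e_m=0$. The event that defines $\omega(T,M)$ puts a separate condition on the bits of $S$ at each level:
\begin{itemize}
\item At level $t_a$ they must equal the column $M_a$. This has probability $2^{-|S\setminus Q|}\,\one[\beta_{t_a}|_Q=M_a|_Q]$.
\item At a level $t$ with $t_a<t<t_{a+1}$, where $t_0=0$ and $t_{m+1}=\infty$, they must be constant on the classes of $\pi_a$. By compatibility, the elements of $Q$ in one class already agree at level $t$. So this has probability $2^{-e_a}$.
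\end{itemize}
Multiplying these probabilities gives
\begin{equation}\label{eq:product}
\omega(T,M)=C_M\prod_{a=1}^m2^{-(e_{a-1}-e_a)t_a}\,\one[\beta_{t_a}|_Q=M_a|_Q],
\end{equation}
where $C_M=2^{e_0+\dots+e_{m-1}-m|S\setminus Q|}$ does not depend on $T$.

Given $\sigma$, this expression involves only the $m\le d$ columns in $T$. So it contributes nothing to $\Psi_{R,Z}$ when $|Z|>d$, which proves the first assertion.

For the second, fix $Z'\subseteq Z$, a matrix $M$, and a pattern $P$ with respect to $A$. We claim that on $P$ the function
\[
T\mapsto\E[\omega(T,M)\mid\sigma,\beta_{Z'}]
\]
is a constant multiple of a geometric weight. All the levels $\delta(i,j)$ with $i,j\in Q$ are anchors, so compatibility holds either for all $T\in P$ or for none. Assume that it holds.

The indicators in~\eqref{eq:product} are conditionally independent. The conditional expectation of the $a$-th one depends on $t_a$ only through the anchor that it equals or the gap that contains it, so it is constant on $P$. The factor $2^{-(e_{a-1}-e_a)t_a}$ is also constant on $P$ when $t_a$ is an anchor. Suppose instead that $t_a$ is free. The column $M_a$ splits some class of $\pi_{a-1}$, and by compatibility it separates no two elements of $Q$ that lie in one class. So the number of classes disjoint from $Q$ increases, and $e_{a-1}-e_a\ge1$. These exponents have sum at most $e_0\le d$, and the claim follows.

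There are finitely many choices of $M$, $P$ and $U$. By~\eqref{eq:expand} and Lemma~\ref{lem:sumout}, the conditional expectation of $\E[\Phi_S\mid x_{R'}]$ given $\sigma$ and $\beta_{Z'}$ lies in $\cW(A)$. The vector $\Psi_{R,Z}$ is a finite linear combination of such vectors.
\end{proof}

\appendix

\section{The refutation}\label{sec:upper}

We prove Part 1 of Theorem~\ref{thm:main}. Suppose that $\tE$ is a level-$s$ pseudo-expectation. Define $\theta_s=0$ and $\theta_j=1+q^{\binom{j}{r-2}}\theta_{j+1}$ for $j<s$. Then $\theta_0=\sum_{i<s}q^{\binom i{r-1}}<n$.

Let $v=(v_1,\dots,v_j)$ be a sequence of distinct vertices, and let $\psi$ be a $q$-coloring of $\binom{[j]}{r-1}$. Let $I$ be the indicator that $\{v_{i_1},\dots,v_{i_r}\}$ has color $\psi(\{i_1,\dots,i_{r-1}\})$ for all $i_1<\dots<i_r\le j$. For a vertex $w$ outside $v$, let $I_w$ be the indicator that $I=1$ and that $\{v_i:i\in J\}\cup\{w\}$ has color $\psi(J)$ for all $J\in\binom{[j]}{r-1}$. If $I_w=1$ we call $w$ a \emph{candidate}. Put $Y=\sum_wI_w$, and note that $IY=Y$.

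\begin{claim}
For all $j\le s$ and all $v$ and $\psi$, we have $\tE[I\cdot(\theta_j-Y)]\ge0$.
\end{claim}

For $j=0$ the claim says that $\theta_0\ge n$, which is the desired contradiction.

\begin{proof}
We use downward induction on $j$. If $j=s$, then $\psi$ has a monochromatic set of size $k-1$. Together with any candidate, the corresponding vertices form a monochromatic $k$-set. So $\tE[I_w]=0$ for all $w$, and the claim holds.

Let $j<s$ and fix $w$. The coloring $\psi$ has $q^{\binom j{r-2}}$ extensions to $\binom{[j+1]}{r-1}$. For each of them, the indicator attached to the sequence $(v,w)$ is $I_w$. If $w$ is a candidate, then every other candidate is a candidate for $(v,w)$ under exactly one extension. Summing the induction hypothesis over the extensions gives
\[
0\le\tE\big[I_w\cdot\big(q^{\binom j{r-2}}\theta_{j+1}-(Y-1)\big)\big]=\tE[I_w\cdot(\theta_j-Y)].
\]
Summing over $w$ gives $\tE[Y(\theta_j-Y)]\ge0$. Now use the identity
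\[
\theta_j\,I\cdot(\theta_j-Y)=\big(I\cdot(\theta_j-Y)\big)^2+Y(\theta_j-Y),
\]
in which the squared function lies in $\cP_{j+1}\subseteq\cP_s$, and divide by $\theta_j\ge1$.
\end{proof}

Unrolling the induction gives an explicit SOS identity in which every monomial touches at most $s+1$ vertices. For $r=q=2$ we have $s=2k-3$ and $\theta_0=2^{2k-3}-1$. With $n=4^k$, the identity has degree $O(k^2)$ and size $n^{O(s)}2^{O(s^2)}=2^{O(k^2)}$.

\section{Shift graphs}\label{sec:shift}

We prove Theorem~\ref{thm:hom}. Let $X$ be the shift graph whose vertices are the $r$-subsets of $[n]$, with an edge between $\{i_1,\dots,i_r\}$ and $\{i_2,\dots,i_{r+1}\}$ whenever $i_1<\dots<i_{r+1}$. For any $r$, Ramsey's theorem shows that $X$ has no homomorphism to $B$ once $n$ is large.

\begin{lemma}\label{lem:cv}
For every $N$ there are $r=O_A(\log^*N)$ and a rule that colors $r$-sets by vertices of $A$, such that in every view the two ends of each edge of $X$ receive adjacent vertices of $A$.
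\end{lemma}

Given the lemma, choose $N$ so large that $N\ge400(rD)^6$. Lemma~\ref{lem:main} with $d=rD$ shows that $\tE$ is nonnegative on the squares of all polynomials of degree at most $D$. Its local distributions are supported on partial homomorphisms to $A$, so it satisfies the edge constraints. This proves the theorem.

\begin{proof}[Proof of Lemma~\ref{lem:cv}]
Since $A$ contains an odd cycle, there are a vertex $a_0$ and a number $g$ such that $A$ has a closed walk at $a_0$ of every length greater than $g$.

Consider an increasing sequence $i_1<i_2<\cdots$ in $[n]$. For $j\in[g]$ give position $b$ the color
\[
\gamma_j(b)=\big(\phi(t),\,x_{i_b}(t)\big),\qquad t=\delta(i_b,i_{b+j}).
\]
Then $\gamma_j(b)\ne\gamma_j(b+j)$. Indeed, if the two levels differ then so do their images under $\phi$, and if they are equal then the two bits differ.

We now describe a translation-invariant procedure that takes any colorings $\gamma_1,\dots,\gamma_g$ of $\mathbb Z$ with this property, each with $2N$ colors, and outputs a walk in $A$. Write the colors in binary. Replace $\gamma_j(b)$ by the first index at which it differs from $\gamma_j(b+j)$, together with its own bit at that index. This is the Cole--Vishkin step. It preserves the property and reduces $m$ colors to $2\lceil\log m\rceil$. After $O(\log^*N)$ steps each $\gamma_j$ has at most six colors.

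The tuple $(\gamma_1,\dots,\gamma_g)$ now takes at most $6^g$ values, and it distinguishes any two positions at distance at most $g$. Go through these values in order, and mark each position with the current value unless a position within distance $g$ is already marked. Consecutive marks are at distance between $g+1$ and $2g+1$. Output $a_0$ at the marks, and between consecutive marks follow a fixed closed walk of the right length.

The output at a position depends only on the initial colors within distance $O_A(\log^*N)$. So it is a function of the view of $r=O_A(\log^*N)$ consecutive terms of the sequence, and this function is our rule. The initial colors defined by any $r+1$ terms extend to colorings of $\mathbb Z$ with the required property. Hence the two ends of an edge of $X$ receive consecutive vertices of a walk in $A$.
\end{proof}

\end{document}
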